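\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand*{\diff}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title[Lebesgue spectrum for time-changes of linear flows]{Lebesgue spectrum for time-changes of linear flows on tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a minimal linear flow on the torus $\T^n$, $n\geq 2$. We show that either all its smooth time-changes are rigid, or a dense set of them have countable Lebesgue spectrum, and we find the arithmetic condition which separates the two cases. We obtain the analogous classification in the real-analytic category. In particular, there are real-analytic time-changes with countable Lebesgue spectrum on $\T^3$, the lowest possible dimension; Abdedou, Fayad and Kessi had constructed an example on $\T^5$. With no arithmetic assumption, we obtain countable Lebesgue spectrum in class $\mathscr{C}^r$ for every $r<n-1$. The threshold $n-1$ is optimal for almost every linear flow.
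\end{abstract}

\maketitle

\section{Introduction}

A linear flow $\phi_t(x)=x+t\alpha$ on $\T^n=\R^n/\Z^n$ is the basic model of quasi-periodic motion, and its spectrum is pure point. A \emph{time-change} has the same orbits, but travels along them with variable speed. The problem of deciding which spectra can be produced in this way goes back to Kolmogorov \cite{Kol53,Kol54}, who showed that nothing new appears if $\alpha$ is Diophantine and the speed is sufficiently regular.

For Liouville vectors there are other possibilities. On $\T^2$, analytic time-changes can be weakly mixing \cite{Shk} or have mixed spectrum \cite{FKW}. However, by the work of Katok \cite{Kat67} and Kochergin \cite{Koc72}, smooth time-changes on $\T^2$ have singular spectrum and are never mixing. To obtain mixing in dimension two, one has to lower the regularity \cite{Koc02} or to introduce a fixed point; in the latter setting, Fayad, Forni and Kanigowski found flows with countable Lebesgue spectrum \cite{FFK}. In the measurable category there is no obstruction, since every ergodic transformation of a non-atomic space induces one with countable Lebesgue spectrum \cite{AFT}.

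In higher dimension, the known smooth examples are built over specially designed vectors. Starting from a construction of Yoccoz \cite{Yoc}, Fayad obtained mixing analytic time-changes on $\T^3$ \cite{Fay02}, and later smooth mixing ones with singular spectrum \cite{Fay06}. Abdedou, Fayad and Kessi constructed an analytic time-change with countable Lebesgue spectrum on $\T^5$ \cite{AFK}. To our knowledge, it has remained open whether such an example exists on $\T^3$ or $\T^4$, and which linear flows admit a smooth time-change with Lebesgue spectrum, or even a mixing one.

This paper answers these questions. Throughout, $n\geq2$ and the coordinates of $\alpha\in\R^n$ are rationally independent. For integers $K\geq1$, let
$$
\psi_\alpha(K)=\min\{|m\cdot\alpha| : m\in\Z^n,\ 0<|m|\leq K\},
$$
where $|m|$ is the supremum norm. We call a flow \emph{rigid} if it converges uniformly to the identity along a sequence of times tending to infinity. A rigid flow has singular spectrum and is not mixing.

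\begin{theorem}\label{thm:smooth}
For the linear flow in direction $\alpha$, the following are equivalent:
\begin{enumerate}
\item[(a)] some $\mathscr{C}^\infty$ time-change has countable Lebesgue spectrum;
\item[(b)] some $\mathscr{C}^\infty$ time-change is mixing;
\item[(c)] some $\mathscr{C}^\infty$ time-change is not rigid;
\item[(d)] $\psi_\alpha(K)=O(K^{-r})$ for every $r>0$.
\end{enumerate}
The same equivalence holds for real-analytic time-changes, with \textup{(d)} replaced by
\begin{enumerate}
\item[(d$'$)] $\psi_\alpha(K)=O(e^{-cK})$ for some $c>0$.
\end{enumerate}
In both cases, when the conditions hold, the time-changes in \textup{(a)} are dense in the $\mathscr{C}^\infty$ topology.
\end{theorem}

By a theorem of Khintchine \cite{Khi} (see also \cite{Mos}), if $n\geq3$ there are vectors $\alpha$ for which $\psi_\alpha$ is eventually smaller than any prescribed positive decreasing function. Hence \emph{analytic time-changes with countable Lebesgue spectrum exist on $\T^n$ if and only if $n\geq3$.} In finite regularity we can treat every $\alpha$. For non-integer $r$, we denote by $\mathscr{C}^r$ the usual H\"older class.

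\begin{theorem}\label{thm:finite}
For every $\alpha$ and every $0<r<n-1$, the linear flow in direction $\alpha$ has time-changes of class $\mathscr{C}^r$, arbitrarily $\mathscr{C}^r$-close to it, with countable Lebesgue spectrum. More generally, this holds whenever $\psi_\alpha(K)=O(K^{-r'})$ for some $r'>r$. On the other hand, for almost every $\alpha$ and every $r>n-1$, all $\mathscr{C}^r$ time-changes have pure point spectrum.
\end{theorem}

The last assertion is Kolmogorov's classical argument, and is included to show that the threshold is sharp. We do not treat the critical case $r=n-1$. Our time-changes are random lacunary Fourier series (see Theorem \ref{thm:main}), so we make no claim about the spectrum of the particular flows in \cite{Fay02}.

The mechanism behind the proof is shearing, as in \cite{Fay02,FU,FFK,AFK}. The difficulty can be described informally as follows. For long stretches of time, only one Fourier mode of the time-change produces a growing shear. This shear vanishes at the critical points of the mode, where stationary phase gives a decay of order $t^{-1/2}$, which just fails to be square-integrable. In the Diophantine case, moreover, the shear of each single mode is only a small power of $t$.

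Our strategy has a parallel in Ravotti's proof of polynomial mixing for time-changes of unipotent flows \cite{Rav}. There, the pointwise bounds which a shearing argument would normally require are replaced by $L^2$-bounds, and the bad points of all time scales are collected in a single exceptional set. Here the exceptional set is a union of neighbourhoods of the critical points of all the modes, and we work with observables which vanish on it. Outside this set, Plancherel's Theorem gives an $L^2$-bound for the effect of the shear. Averaging over the coefficients of the time-change, in the tradition of \cite{Kah}, allows us to combine it with the contributions of all the earlier modes; see Proposition \ref{prop:main}.

\section{Preliminaries and statement of the main result}

We first express the spectral measures of a time-change in terms of the linear flow. We then select the Fourier modes used in the construction, and in \S\ref{sec:main} we state the result from which Theorems \ref{thm:smooth} and \ref{thm:finite} will be deduced. We write $e(u)=e^{2\pi iu}$.

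\subsection{Time-changes}\label{sec:tc}
For a continuous function $f$ on $\T^n$, let
$$
I_sf(x)=\int_0^s f(x+r\alpha)\diff r .
$$
The time-change generated by a continuous function $\tau>0$ is the flow $\{\phi^\tau_t\}_{t\in\R}$ defined by
$$
\phi^\tau_t(x)=x+s\alpha,\qquad\text{where } I_s\tau(x)=t .
$$
Its regularity is, by definition, that of $\tau$. It preserves the measure $\mu^\tau=\tau\diff x$ and is ergodic.

Multiplying $\tau$ by a constant rescales time linearly. If two generators differ by the derivative in direction $\alpha$ of an $L^2$ function, then the two flows are measurably isomorphic, see \cite[\S9]{Kat03}.

\subsection{Spectral measures}\label{sec:spec}
For $f,g\in L^2(\mu^\tau)$, the spectral measure $\sigma_{f,g}$ is defined by
$$
\int f\circ\phi^\tau_t\cdot\overline g\diff\mu^\tau=\int_\R e^{i\lambda t}\diff\sigma_{f,g}(\lambda).
$$
Suppose that all these measures are absolutely continuous on $\R\setminus\{0\}$. By ergodicity and the Spectral Theorem, the space of functions with zero average is then a direct integral $\int^\oplus H_\lambda\diff\lambda$, on which the flow acts as multiplication by $e^{i\lambda t}$. The flow has \emph{countable Lebesgue spectrum} if, in addition, $\dim H_\lambda=\infty$ for almost every $\lambda$. Given $f_1,\dots,f_N$, the densities of the measures $\sigma_{f_d,f_{d'}}$ at $\lambda$ form the Gram matrix of $N$ vectors of $H_\lambda$. Thus $\dim H_\lambda\geq N$ at almost every point where this matrix is invertible.

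\begin{lemma}\label{lem:formula}
Let $F,G$ be bounded measurable functions on $\T^n$ and let $\zeta\in\mathscr{C}^\infty_c(\R)$. Then
$$
\int\zeta\diff\sigma_{F/\tau,G/\tau}=\lim_{S\to\infty}\frac1{2\pi}\int_\R\zeta(\lambda)\int_{-S}^S\int_{\T^n}F(x+s\alpha)\overline{G(x)}\,e^{-i\lambda I_s\tau(x)}\diff x\diff s\diff\lambda .
$$
\end{lemma}
\begin{proof}
Let $\widehat\zeta(t)=\int\zeta(\lambda)e^{-i\lambda t}\diff\lambda$. By Fourier inversion and the substitution $t=I_s\tau(x)$, the left-hand side multiplied by $2\pi$ equals
$$
\int_{\T^n}\int_\R\widehat\zeta(t)\,\frac F\tau(\phi^\tau_t(x))\,\overline{G(x)}\diff t\diff x=\int_{\T^n}\int_\R\widehat\zeta(I_s\tau(x))\,F(x+s\alpha)\overline{G(x)}\diff s\diff x .
$$
The last integral converges absolutely, since $|I_s\tau|\geq|s|\min\tau$. We truncate it to $|s|\leq S$ and apply Fubini's Theorem.
\end{proof}

\subsection{Admissible sequences}

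\begin{definition}\label{def:adm}
Let $0<\delta<1$. A sequence $(m_j)_{j\geq0}$ in $\Z^n$ is \emph{$\delta$-admissible} if any two consecutive terms are linearly independent, and the numbers $\omega_j=m_j\cdot\alpha$ are positive and satisfy $\omega_0\leq1/3$ and $\omega_{j+1}^{1-\delta}\leq\omega_j$. The associated \emph{periods} and \emph{weights} are
$$
P_j=\omega_j^{-1}\quad(j\geq0),\qquad w_j=\omega_{j-1}^{1-\delta}\quad(j\geq1).
$$
\end{definition}

It follows from the definition that
\begin{equation}\label{eq:scales}
w_{j+2}\leq\omega_j\leq w_{j+1},\qquad \frac{\omega_j}{\omega_{j-1}}\leq\frac{w_{j+1}}{w_j}\leq3^{-\delta(1-\delta)},\qquad \log P_j\geq(1-\delta)^{-j}.
\end{equation}
The vectors $m_j$ are distinct, so $|m_j|\to\infty$.

\begin{lemma}\label{lem:choice}
For every $\alpha$ and $0<\delta<1$, there is a $\delta$-admissible sequence such that $w_j\leq\psi_\alpha(|m_j|-1)^{(1-\delta)^2}$ for all large $j$.
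\end{lemma}
\begin{proof}
The numbers $m\cdot\alpha$, $m\in\Z^n$, are dense in $\R$. Let $m_0$ be a shortest integer vector with $0<m\cdot\alpha\leq1/3$ and, inductively, let $m_j$ be a shortest one with $0<m\cdot\alpha\leq\omega_{j-1}^{1/(1-\delta)}$. By minimality, each $m_j$ is primitive. If $m_{j+1}$ were parallel to $m_j$, it would therefore be an integer multiple of it, contradicting $0<\omega_{j+1}<\omega_j$. When $|m_j|\geq2$, minimality also gives $\psi_\alpha(|m_j|-1)>\omega_{j-1}^{1/(1-\delta)}=w_j^{1/(1-\delta)^2}$.
\end{proof}

\subsection{The main result}\label{sec:main}
Let $R_j,\theta_j$, for $j\geq1$, be independent random variables, where $R_j$ has density $2R$ on $[0,1]$ and $\theta_j$ is uniform on $\T$. In other words, $R_je(\theta_j)$ is uniform in the unit disc. We denote the probability space by $\Omega$ and the expectation by $\E$.

\begin{theorem}\label{thm:main}
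Let $(m_j)_{j\geq0}$ be a $\delta$-admissible sequence, and let
$$
\xi(x)=\sum_{j\geq1}w_jR_j\cos2\pi(m_j\cdot x+\theta_j).
$$
Almost surely, for Lebesgue almost every $\kappa>\sum_jw_j$, the time-change generated by $\tau=\kappa+\xi$ has countable Lebesgue spectrum.
\end{theorem}

The $j$-th mode of $\xi$ starts to shear at time $1/w_j$, and its shear grows up to a time of order $P_j$. Admissibility ensures that consecutive ranges overlap. The sizes of the vectors $m_j$ play no role in Theorem \ref{thm:main}; they only determine the regularity of $\xi$.

\section{Estimates on oscillatory integrals}

Fix a $\delta$-admissible sequence and a number $\Lambda>1$, and let $\mathcal I=\{\lambda\in\R:\Lambda^{-1}<|\lambda|<\Lambda\}$. In this section and the next, $\lambda\in\mathcal I$. Constants denoted by $C$, or implied by $\lesssim$ and $\asymp$, depend only on $\delta$, $\omega_0$ and $\Lambda$, and may change from line to line.

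\subsection{The exceptional set and the main estimate}
Integrating term by term, we find
\begin{equation}\label{eq:Is}
I_s\xi(x)=\sum_{j\geq1}R_jA_j(s)\cos2\pi\Big(m_j\cdot x+\theta_j+\frac{s\omega_j}2\Big),\qquad A_j(s)=w_j\frac{\sin(\pi s\omega_j)}{\pi\omega_j}.
\end{equation}
Since $w_jP_j\geq1$, the amplitudes satisfy
\begin{equation}\label{eq:A}
\frac2\pi\, w_j\dist(s,P_j\Z)\leq|A_j(s)|\leq w_j\dist(s,P_j\Z),\qquad 1+|A_j(s)|\leq2w_jP_j .
\end{equation}

The critical points of $\cos2\pi u$ are $0$ and $1/2$. Let $\varepsilon_j=1/(20j^2)$. Choose smooth functions $\chi_j\colon\T\to[0,1]$, with $\|\chi_j'\|_\infty\leq2/\varepsilon_j$, which vanish within distance $\varepsilon_j$ of $\{0,1/2\}$ and equal $1$ at distance at least $2\varepsilon_j$. Define
$$
\Xi(x)=\prod_{j\geq1}\chi_j(m_j\cdot x+\theta_j).
$$
Since $\sum_j8\varepsilon_j<2/3$, we have $\Xi=1$ on a set of measure at least $1/3$. In view of Lemma \ref{lem:formula}, the quantities to be estimated are
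$$
c_v(s,\lambda)=\int_{\T^n}\Xi(x+s\alpha)\,\Xi(x)\,e^{-i\lambda I_s\xi(x)}e(-v\cdot x)\diff x,\qquad v\in\Z^n .
$$
They are continuous in $s$ and bounded by $1$.

\begin{proposition}\label{prop:main}
We have
$$
\lim_{S\to\infty}\ \sup_{\lambda\in\mathcal I,\ v\in\Z^n}\ \int_{|s|\geq S}\E|c_v(s,\lambda)|^2\diff s=0 .
$$
\end{proposition}

The proof will be completed in Section \ref{sec:res}. We start by separating the modes. Let
$$
g_j(u)=\chi_j(u+s\omega_j)\chi_j(u)\exp\big(-i\lambda R_jA_j(s)\cos2\pi(u+s\omega_j/2)\big),\qquad p_j(l,s)=\E|\widehat g_j(l)|^2,
$$
where $\widehat g_j(l)$, $l\in\Z$, are the Fourier coefficients of $g_j$. Let also
$$
\mathcal L_N(v)=\{(l_1,\dots,l_N)\in\Z^N: l_1m_1+\dots+l_Nm_N=v\}.
$$
By \eqref{eq:Is} and bounded convergence, $c_v(s,\lambda)$ is the limit, as $N\to\infty$, of
$$
\int_{\T^n}e(-v\cdot x)\prod_{j\leq N}g_j(m_j\cdot x+\theta_j)\diff x=\sum_{l\in\mathcal L_N(v)}\prod_{j\leq N}\widehat g_j(l_j)e(l_j\theta_j).
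$$
The terms of this sum are orthogonal as functions of the phases $\theta_j$, and the $R_j$ are independent. Therefore
\begin{equation}\label{eq:parseval}
\E|c_v(s,\lambda)|^2=\lim_{N\to\infty}\sum_{l\in\mathcal L_N(v)}\prod_{j\leq N}p_j(l_j,s).
\end{equation}

\subsection{Estimates for a single mode}
For $\eta\in\mathscr{C}^1(\T)$, $l\in\Z$ and $A\in\R$, set
$$
G_\eta(l,A)=\int_\T\eta(u)e^{-iA\cos2\pi u}e(-lu)\diff u .
$$
Let $\eta_{j,\beta}(u)=\chi_j(u+\beta)\chi_j(u-\beta)$, so that $\|\eta_{j,\beta}\|_{\mathscr{C}^1}\lesssim j^2$. A translation of $u$ gives
\begin{equation}\label{eq:pG}
p_j(l,s)=\E\big|G_{\eta_{j,\beta}}(l,\lambda R_jA_j(s))\big|^2,\qquad\text{with }\beta=s\omega_j/2 .
\end{equation}
The following bounds are standard; part (ii) is a case of the Agmon--H\"ormander estimate \cite{AH}.

\begin{lemma}\label{lem:osc}
With absolute implied constants:
\begin{enumerate}
\item[(i)] if $\eta$ vanishes within distance $\varepsilon$ of $\{0,1/2\}$, then $\int_\R|G_\eta(l,A)|^2\diff A\lesssim\varepsilon^{-1}\|\eta\|_\infty^2$;
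\item[(ii)] $\E|G_\eta(l,R_jA)|^2\lesssim\|\eta\|_{\mathscr{C}^1}^2(1+|A|)^{-1}$;
\item[(iii)] if $l\neq0$ and $|l|\geq2|A|$, then $|G_\eta(l,A)|\lesssim\|\eta\|_{\mathscr{C}^1}|l|^{-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), substitute $y=\cos2\pi u$ on each of the intervals $(0,1/2)$ and $(1/2,1)$. By Plancherel's Theorem, the integral is $\lesssim\int_\T|\eta(u)|^2|\sin2\pi u|^{-1}\diff u$.

For (ii), assume first that $\eta=1$. For $z\in\R^2$, let
$$
B(z)=\int_\T e^{-i(z_1\cos2\pi u+z_2\sin2\pi u)}e(-lu)\diff u .
$$
Its modulus depends only on the Euclidean norm of $z$. Hence $\E|G_1(l,R_jA)|^2$ is the average of $|B|^2$ over the disc of radius $|A|$. Split $\T$ into four arcs, on each of which either $|\sin2\pi u|$ or $|\cos2\pi u|$ is at least $1/\sqrt2$. As in (i), the contribution to $B$ of an arc of the first kind has bounded norm in $L^2(\diff z_1)$, uniformly in $z_2$ and $l$. For the other arcs, the roles of $z_1$ and $z_2$ are exchanged. Thus the integral of $|B|^2$ over the disc is $\lesssim|A|$. As $|B|\leq1$, this proves (ii) for $\eta=1$. The general case follows from Minkowski's Inequality, because $G_\eta(l,\cdot)=\sum_k\widehat\eta(k)G_1(l-k,\cdot)$ and $\sum_k|\widehat\eta(k)|\lesssim\|\eta\|_{\mathscr{C}^1}$.

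In (iii), the phase $A\cos2\pi u+2\pi lu$ has first derivative at least $\pi|l|$ in absolute value and second derivative $O(|l|)$. One integration by parts gives the bound.
\end{proof}

From now on, let
$$
h(y)=\frac1{1+y^2}.
$$
We apply \eqref{eq:pG} together with Lemma \ref{lem:osc}(ii) if $|l|\leq4\Lambda a$, and with Lemma \ref{lem:osc}(iii) otherwise. This shows that, for $a\geq1$,
\begin{equation}\label{eq:general}
p_j(l,s)\lesssim\frac{j^4}{a}\,h\Big(\frac la\Big)\qquad\text{whenever } a\leq1+|A_j(s)|\leq2a .
\end{equation}
While the shear of the $j$-th mode is growing, \eqref{eq:general} gives a bound of order $1/(w_js)$. Integrating it in $s$ would cost a factor $\log P_j$, which we cannot afford. The next lemma removes this factor, and it is the only place where the vanishing of $\chi_j$ is used.

\begin{lemma}[Control on the shearing mode]\label{lem:shear}
Let $T_1>0$, and let $\mathcal T$ be the set of numbers $T=2^dT_1$, with $d\geq0$ an integer, such that $2T\leq\varepsilon_jP_j$. For every $l\in\Z$,
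$$
\sum_{T\in\mathcal T}T\sup_{s\in[T,2T]}p_j(l,s)\lesssim\frac{j^4}{w_j}\,h\Big(\frac{l\omega_j}{w_j}\Big).
$$
\end{lemma}
\begin{proof}
If $|l|\geq2\Lambda w_jP_j$, then Lemma \ref{lem:osc}(iii) shows that the sum is $\lesssim j^4P_jl^{-2}\leq j^4w_j^{-1}(w_jP_j/l)^2$, as required. For the remaining $l$ we have $h(l\omega_j/w_j)\asymp1$, and it suffices to bound the sum by $Cj^2/w_j$.

The times under consideration have $\beta=s\omega_j/2\in[0,\varepsilon_j/2]$. For such $\beta$, both $\eta_{j,\beta}$ and $\partial_\beta\eta_{j,\beta}$ vanish within distance $\varepsilon_j/2$ of $\{0,1/2\}$, and they are bounded by $1$ and $4/\varepsilon_j$ respectively. Since
$$
G^*(A):=\sup_{0\leq\beta\leq\varepsilon_j/2}|G_{\eta_{j,\beta}}(l,A)|\leq|G_{\eta_{j,0}}(l,A)|+\int_0^{\varepsilon_j/2}|G_{\partial_\beta\eta_{j,\beta}}(l,A)|\diff\beta,
$$
Lemma \ref{lem:osc}(i) and Minkowski's Inequality give $\|G^*\|_{L^2(\R)}^2\lesssim\varepsilon_j^{-1}\lesssim j^2$. For $T\in\mathcal T$ and $s\in[T,2T]$, we have $|\lambda A_j(s)|\asymp w_jT$ by \eqref{eq:A}. Writing out the expectation in \eqref{eq:pG}, we get
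$$
p_j(l,s)\lesssim\frac1{(w_jT)^2}\int_{|A|\leq Cw_jT}|A|\,G^*(A)^2\diff A .
$$
For fixed $A\neq0$, the sum of $|A|/(w_j^2T)$ over those $T\in\mathcal T$ with $Cw_jT\geq|A|$ is $\lesssim1/w_j$. The claim follows.
\end{proof}

\begin{lemma}[Control on the later modes]\label{lem:later}
For every $T>0$, we have
$$
\sum_{l\in\Z}\ \sup_{0\leq s\leq T}p_j(l,s)\leq(1+CTw_j)^2 .
$$
\end{lemma}
\begin{proof}
The exponent in the definition of $g_j$ equals $-i\lambda R_jw_j\int_0^s\cos2\pi(u+r\omega_j)\diff r$. Hence $\|\partial_sg_j\|_\infty\lesssim j^2\omega_j+w_j\lesssim w_j$, where we used $\omega_j/w_j\leq\omega_j^\delta$ and \eqref{eq:scales}. By Minkowski's Inequality and Parseval's Identity, for every value of $R_j$,
$$
\Big(\sum_l\sup_{0\leq s\leq T}|\widehat g_j(l)|^2\Big)^{1/2}\leq\|\chi_j^2\|_2+\int_0^T\|\partial_sg_j\|_2\diff s\leq1+CTw_j .
$$
It remains to square and take expectations.
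\end{proof}

\section{Resonances between the modes}\label{sec:res}

Fix $J\geq3$. We consider times at which the $J$-th mode is shearing, while the amplitudes of the earlier modes oscillate. Large amplitudes make the relations in \eqref{eq:parseval} unlikely, and small amplitudes occur for few times. The next two lemmas show that these effects compensate exactly.

Call a \emph{pattern} a vector $a=(a_1,\dots,a_{J-2})$ of powers of $2$ with $1\leq a_j\leq2w_jP_j$, and define
$$
E_a=\{s\in\R: a_j\leq1+|A_j(s)|<2a_j\text{ for all }j\leq J-2\},\qquad D_a=\prod_{j=1}^{J-2}\frac{a_j\omega_j+w_{j+1}}{w_j}.
$$
There are at most $(C\log P_{J-2})^J$ patterns and, by \eqref{eq:A}, the sets $E_a$ partition $\R$.

\begin{lemma}[Control on the resonant times]\label{lem:times}
For every pattern $a$ and every $T\geq P_{J-2}$,
$$
\frac1T\int_{E_a\cap[T,2T]}\frac{\diff s}{1+|A_{J-1}(s)|}\leq C^J\frac{D_a}{w_{J-1}}\Big(\frac1T+P_{J-2}^\delta\,\omega_{J-1}\log P_{J-1}\Big).
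$$
\end{lemma}
\begin{proof}
For $0\leq k\leq J-2$, let $E^{(k)}$ be the set of $s$ such that $\dist(s,P_j\Z)\leq\pi a_j/w_j$ for all $1\leq j\leq k$. By \eqref{eq:A}, $E_a\subset E^{(J-2)}$. Let $d_k$ be the supremum of the densities of $E^{(k)}$ in intervals of length at least $P_k$; in particular $d_0=1$.

Inside an interval of length $L\geq P_k$, the $k$-th condition confines $s$ to $O(L\omega_k)$ intervals, which we enlarge to have length $2\pi a_k/w_k+P_{k-1}$. In each of them, $E^{(k-1)}$ has density at most $d_{k-1}$. Hence, by \eqref{eq:scales},
$$
d_k\leq C\Big(\frac{a_k\omega_k}{w_k}+\frac{\omega_k}{\omega_{k-1}}\Big)d_{k-1}\leq C\,\frac{a_k\omega_k+w_{k+1}}{w_k}\,d_{k-1}.
$$
It follows that $E_a$ has density at most $C^JD_a$ in every interval of length at least $P_{J-2}$.

If $4T\leq P_{J-1}$, then $|A_{J-1}(s)|\asymp w_{J-1}T$ on $[T,2T]$, and we obtain the first term of the bound. Otherwise, cover $[T,2T]$ with $O(T\omega_{J-1})$ intervals of length $P_{J-1}$ centred at points of $P_{J-1}\Z$. In one such interval, consider the points of $E_a$ whose distance from the centre lies between $dP_{J-2}$ and $(d+1)P_{J-2}$, for an integer $0\leq d\leq P_{J-1}$. They form a set of measure at most $2C^JD_aP_{J-2}$. On this set the integrand is $\lesssim1/(1+d)$, because $w_{J-1}P_{J-2}\geq1$. Summing over $d$ and over the intervals, we bound the left-hand side by
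$$
C^JD_aP_{J-2}\,\omega_{J-1}\log P_{J-1}.
$$
This is the second term, since $P_{J-2}=P_{J-2}^\delta/w_{J-1}$.
\end{proof}

For $l\in\Z^J$, define
$$
H_a(l)=h\Big(\frac{l_J\omega_J}{w_J}\Big)\,h\Big(\frac{l_{J-1}\omega_{J-1}}{w_{J-1}}\Big)\prod_{j=1}^{J-2}\frac1{a_j}h\Big(\frac{l_j}{a_j}\Big).
$$

\begin{lemma}[Control on the linear relations]\label{lem:relations}
For every pattern $a$ and every $v\in\Z^n$,
$$
\sum_{l\in\mathcal L_J(v)}H_a(l)\leq C^J\frac{w_{J-1}}{D_a}.
$$
\end{lemma}
\begin{proof}
For $1\leq k\leq J-1$, let $N_k(v)$ be the sum, over the solutions of $l_km_k+\dots+l_Jm_J=v$, of the product of the factors of $H_a$ with indices $k,\dots,J$. We prove by downward induction on $k$ that, for all $v$,
\begin{equation}\label{eq:induction}
N_k(v)\leq C^{J-k}\,h\Big(\frac{v\cdot\alpha}{w_k}\Big)\prod_{j=k}^{J-2}\frac{w_{j+1}}{a_j\omega_j+w_{j+1}} .
\end{equation}
Let $k=J-1$. Since $m_{J-1}$ and $m_J$ are linearly independent, there is at most one solution, and it satisfies $l_{J-1}\omega_{J-1}+l_J\omega_J=v\cdot\alpha$. Then \eqref{eq:induction} follows from $w_J\leq w_{J-1}$ and the inequality $h(y)h(y')\leq2h(y+y')$.

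For $k\leq J-2$, we have $N_k(v)=\sum_{l\in\Z}a_k^{-1}h(l/a_k)N_{k+1}(v-lm_k)$. Put $y=v\cdot\alpha$ and $b=a_k\omega_k+w_{k+1}$. The logarithmic derivative of the function $z\mapsto h(z/a_k)h((y-z\omega_k)/w_{k+1})$ is bounded in absolute value by $1/a_k+\omega_k/w_{k+1}\leq2$, so its sum over $\Z$ is comparable to its integral. By the convolution identity for Cauchy densities,
$$
\sum_{l\in\Z}\frac1{a_k}h\Big(\frac l{a_k}\Big)h\Big(\frac{y-l\omega_k}{w_{k+1}}\Big)\lesssim\int_\R\frac1{a_k}h\Big(\frac z{a_k}\Big)h\Big(\frac{y-z\omega_k}{w_{k+1}}\Big)\diff z=\pi\,\frac{w_{k+1}}b\,h\Big(\frac yb\Big).
$$
As $b\leq3w_k$, we have $h(y/b)\leq9h(y/w_k)$, which completes the induction. For $k=1$, the product in \eqref{eq:induction} equals $w_{J-1}/(w_1D_a)$, and $w_1=\omega_0^{1-\delta}$ is a constant.
\end{proof}

\begin{lemma}\label{lem:window}
For all sufficiently large $J$, the following holds uniformly in $\lambda\in\mathcal I$ and $v\in\Z^n$. If $P_{J-2}\leq T_1\leq T_2\leq P_J^{1-\delta/2}$, then
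$$
\int_{T_1}^{T_2}\E|c_v(s,\lambda)|^2\diff s\leq P_{J-2}^{\delta^2/8}\,(1+T_2w_{J+1})^2\Big(\frac1{w_JT_1}+\frac{\log P_{J-1}}{P_{J-1}^{\delta^2}}\Big).
$$
\end{lemma}
\begin{proof}
We use \eqref{eq:parseval} and Fatou's Lemma. For $j>J$, we replace $p_j(l_j,s)$ by its supremum over $0\leq s\leq T_2$ and sum over $l_j$ by means of Lemma \ref{lem:later}. By \eqref{eq:scales}, we have $T_2\sum_{j\geq J+2}w_j\lesssim T_2\omega_J\leq1$, so the modes $j\geq J+2$ contribute a bounded factor. Therefore
\begin{equation}\label{eq:reduce}
\int_{T_1}^{T_2}\E|c_v(s,\lambda)|^2\diff s\lesssim(1+T_2w_{J+1})^2\sup_{v'\in\Z^n}\sum_{l\in\mathcal L_J(v')}\int_{T_1}^{T_2}\prod_{j\leq J}p_j(l_j,s)\diff s .
\end{equation}

Fix a pattern $a$ and $l\in\Z^J$. For $s\in E_a$, the bounds \eqref{eq:general} and \eqref{eq:A} give
$$
\prod_{j\leq J-1}p_j(l_j,s)\leq\frac{(CJ^4)^{J-1}}{1+|A_{J-1}(s)|}\,h\Big(\frac{l_{J-1}\omega_{J-1}}{w_{J-1}}\Big)\prod_{j=1}^{J-2}\frac1{a_j}h\Big(\frac{l_j}{a_j}\Big).
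$$
Cover $[T_1,T_2]$ with the intervals $[T,2T]$, where $T=2^dT_1\leq T_2$. If $J$ is large, then $2T_2\leq\varepsilon_JP_J$ by \eqref{eq:scales}. On each interval, we bound $p_J(l_J,s)$ by its supremum and apply Lemma \ref{lem:times}, with $1/T\leq 1/T_1$. We then sum over $T$ by Lemma \ref{lem:shear}, and obtain
$$
\int_{E_a\cap[T_1,T_2]}\prod_{j\leq J}p_j(l_j,s)\diff s\leq(CJ^4)^J\,H_a(l)\,\frac{D_a}{w_{J-1}}\Big(\frac1{w_JT_1}+\frac{P_{J-2}^\delta\,\omega_{J-1}}{w_J}\log P_{J-1}\Big).
$$
By Definition \ref{def:adm}, $P_{J-2}^\delta\omega_{J-1}/w_J=(P_{J-2}/P_{J-1})^\delta\leq P_{J-1}^{-\delta^2}$.

When we sum over $l\in\mathcal L_J(v')$, Lemma \ref{lem:relations} cancels the factor $D_a/w_{J-1}$. Summing also over the patterns, we see that the supremum in \eqref{eq:reduce} is at most
$$
(CJ^4\log P_{J-2})^J\Big(\frac1{w_JT_1}+\frac{\log P_{J-1}}{P_{J-1}^{\delta^2}}\Big).
$$
Finally, $J=O(\log\log P_{J-2})$ by \eqref{eq:scales}. Hence the logarithm of the first factor is $O((\log\log P_{J-2})^2)$, which is $o(\log P_{J-2})$ as $J\to\infty$.
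\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Translating $x$ by $s\alpha$ shows that $|c_v(-s,\lambda)|=|c_v(s,-\lambda)|$, so we only need to consider $s>0$. Let
$$
t_J=P_{J-2}^{\delta^2/4}/w_J=P_{J-2}^{\delta^2/4}P_{J-1}^{1-\delta},\qquad\text{so that}\qquad P_{J-2}\leq t_J\leq P_{J-1}^{1-\delta/2}.
$$
We split $[t_J,t_{J+1}]$ at $P_{J-1}$ and, for large $J$, apply Lemma \ref{lem:window} to both pieces. Since $P_{J-1}w_{J+1}\leq1$,
$$
\int_{t_J}^{P_{J-1}}\E|c_v|^2\diff s\leq4P_{J-2}^{\delta^2/8}\big(P_{J-2}^{-\delta^2/4}+P_{J-1}^{-\delta^2}\log P_{J-1}\big)\lesssim P_{J-2}^{-\delta^2/8}.
$$
Since $t_{J+1}w_{J+1}=P_{J-1}^{\delta^2/4}$ and $w_JP_{J-1}=P_{J-1}^\delta$,
$$
\int_{P_{J-1}}^{t_{J+1}}\E|c_v|^2\diff s\leq4P_{J-2}^{\delta^2/8}P_{J-1}^{\delta^2/2}\big(P_{J-1}^{-\delta}+P_{J-1}^{-\delta^2}\log P_{J-1}\big)\lesssim P_{J-2}^{-\delta^2/8}.
$$
These bounds are uniform in $\lambda$ and $v$, and they are summable in $J$ by \eqref{eq:scales}. As $t_J\to\infty$, the proposition follows.
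\end{proof}

\section{Proof of the main result}

\subsection{Absolute continuity}
For $\tau=\kappa+\xi$ with $\kappa>\sum_jw_j$, consider the observables
$$
f_k(x)=e(k\cdot x)\,\Xi(x)/\tau(x),\qquad k\in\Z^n .
$$
For the pair $f_k,f_{k'}$, the innermost integral in Lemma \ref{lem:formula} is $e^{-i(\lambda\kappa-2\pi k\cdot\alpha)s}c_{k'-k}(s,\lambda)$. Note that $c_v$ does not depend on $\kappa$. By Proposition \ref{prop:main}, it is square-integrable on $\Omega\times\R\times\mathcal I$. Let $\widehat c_v(\cdot,\lambda)$ be its Fourier transform in the variable $s$, and define
$$
\rho_{k,k'}(\kappa,\lambda)=\frac1{2\pi}\,\widehat c_{k'-k}(\lambda\kappa-2\pi k\cdot\alpha,\lambda).
$$
We will use Plancherel's Theorem in the form
\begin{equation}\label{eq:kappa}
\int_\R|\widehat b(\lambda\kappa)|^2\diff\kappa\leq2\pi\Lambda\int_\R|b(s)|^2\diff s\qquad\text{for } b\in L^2(\R),\ \lambda\in\mathcal I .
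\end{equation}

\begin{lemma}\label{lem:ac}
Almost surely, for almost every $\kappa>\sum_jw_j$, all spectral measures of $\{\phi^\tau_t\}_{t\in\R}$ are absolutely continuous on $\R\setminus\{0\}$, and the density of $\sigma_{f_k,f_{k'}}$ is $\rho_{k,k'}(\kappa,\cdot)$.
\end{lemma}
\begin{proof}
By \eqref{eq:kappa} and Proposition \ref{prop:main}, the functions
$$
\frac1{2\pi}\int_{-S}^Se^{-i(\lambda\kappa-2\pi k\cdot\alpha)s}c_{k'-k}(s,\lambda)\diff s
$$
converge to $\rho_{k,k'}$ in $L^2(\Omega\times\R\times\mathcal I)$ as $S\to\infty$. Along a subsequence, almost surely and for almost every $\kappa$, they converge in $L^2(\mathcal I)$. By Lemma \ref{lem:formula}, $\sigma_{f_k,f_{k'}}$ has density $\rho_{k,k'}(\kappa,\cdot)$ on $\mathcal I$. Letting $\Lambda\to\infty$ along the integers, we get the same conclusion on $\R\setminus\{0\}$, simultaneously for all $k,k'$.

The functions $f$ for which $\sigma_{f,f}$ is absolutely continuous on $\R\setminus\{0\}$ form a closed invariant subspace $V$ of $L^2(\mu^\tau)$. Let $Y=\{\Xi>0\}$. If $g$ is orthogonal to all the $f_k$, then all Fourier coefficients of $\Xi g$ vanish, and so $g=0$ on $Y$. Hence $V$ contains all functions supported in $Y$ and, by invariance, all functions supported in any of the sets $\phi^\tau_t(Y)$. Since $Y$ has positive measure and the flow is ergodic, countably many of these sets cover $\T^n$ up to a null set. Thus $V=L^2(\mu^\tau)$.
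\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
It remains to prove that $\dim H_\lambda=\infty$ almost everywhere. The first step is the translation argument used by Helson for weighted operators over rotations \cite{Hel}. The second produces almost orthogonal cyclic spaces, in the spirit of \cite{FFK}.

\begin{lemma}\label{lem:positive}
At almost every point of $\Omega\times\R\times\mathcal I$, there is $k\in\Z^n$ such that $\rho_{k,k}(\kappa,\lambda)\neq0$.
\end{lemma}
\begin{proof}
Fix a point of $\Omega\times\mathcal I$ at which $c_0(\cdot,\lambda)\in L^2(\R)$. This function is continuous, and $c_0(0,\lambda)=\int\Xi^2\diff x\geq1/3$. Hence the set $Z$ where $\widehat c_0(\cdot,\lambda)\neq0$ has positive measure. The numbers $2\pi k\cdot\alpha$ are dense in $\R$, so the union of the translates $Z+2\pi k\cdot\alpha$ has full measure, by the Lebesgue Density Theorem. It therefore contains $\lambda\kappa$ for almost every $\kappa$.
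\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Fix $k\in\Z^n$ and $N\geq1$, and consider the matrices
$$
M_J=\big(\rho_{k+dm_J,\,k+d'm_J}\big)_{1\leq d,d'\leq N}.
$$
We claim that $M_J\to\rho_{k,k}\,\mathrm{Id}$ in $L^2(\Omega\times\R\times\mathcal I)$ as $J\to\infty$. For the diagonal entries, \eqref{eq:kappa} gives
$$
\|\rho_{k+dm_J,\,k+dm_J}-\rho_{k,k}\|_2^2\lesssim\int_{\mathcal I}\int_\R|e(d\omega_Js)-1|^2\,\E|c_0(s,\lambda)|^2\diff s\diff\lambda,
$$
which tends to zero by dominated convergence. For $d\neq d'$, it gives
$$
\|\rho_{k+dm_J,\,k+d'm_J}\|_2^2\lesssim\int_{\mathcal I}\int_\R\E|c_{(d'-d)m_J}(s,\lambda)|^2\diff s\diff\lambda .
$$
Since $|m_J|\to\infty$, the Riemann--Lebesgue Lemma shows that $c_{(d'-d)m_J}\to0$ pointwise. By bounded convergence, the integral over any bounded range of $s$ tends to zero. The rest of the integral is small uniformly in $J$, by Proposition \ref{prop:main}. This proves the claim.

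Along a subsequence, the convergence holds almost everywhere. Thus, at almost every point where $\rho_{k,k}\neq0$, some $M_J$ is invertible. By Lemma \ref{lem:ac}, $M_J$ is the matrix of spectral densities of the $N$ functions $f_{k+dm_J}$. We now let $k$ vary and use Lemma \ref{lem:positive}, Fubini's Theorem and \S\ref{sec:spec}. Almost surely and for almost every $\kappa>\sum_jw_j$, we obtain $\dim H_\lambda\geq N$ for almost every $\lambda\in\mathcal I$. Since $N$ and $\Lambda$ are arbitrary, the theorem follows.
\end{proof}

\subsection{Proof of Theorems \ref{thm:smooth} and \ref{thm:finite}}
Given $\delta$, take the sequence provided by Lemma \ref{lem:choice}, and fix a realization of $\xi$ for which the conclusion of Theorem \ref{thm:main} holds. Let $\tau_0$ be a positive trigonometric polynomial with average $\kappa_0$. Then $\tau_0-\kappa_0$ is the derivative in direction $\alpha$ of a trigonometric polynomial. By \S\ref{sec:tc}, for small $\varepsilon>0$, the time-change generated by $\tau_0+\varepsilon\xi$ is isomorphic to the one generated by $\varepsilon(\kappa_0/\varepsilon+\xi)$. Consequently,
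\begin{equation}\label{eq:dense}
\tau_0+\varepsilon\xi\ \text{ gives countable Lebesgue spectrum for almost every small }\varepsilon>0 .
\end{equation}
For the existence statements, we only need to check the regularity of $\xi$. Note that $\sum_jw_j^\gamma<\infty$ for every $\gamma>0$, by \eqref{eq:scales}.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Assume that $\psi_\alpha(K)=O(K^{-r'})$ for some $r'>r$. By Dirichlet's Theorem, this is always the case if $r<n-1$. Choose $\delta$ so small that $r''=(1-\delta)^2r'>r$. Lemma \ref{lem:choice} gives $w_j=O(|m_j|^{-r''})$, and so $w_j|m_j|^r=O(w_j^{1-r/r''})$ is summable. Hence $\xi\in\mathscr{C}^r$, and we apply \eqref{eq:dense} with $\tau_0=1$.

For almost every $\alpha$ and every $r'>n-1$, we have $\inf_{m\neq0}|m|^{r'}|m\cdot\alpha|>0$. If $\tau\in\mathscr{C}^r$ with $r>n-1$, choose $r'\in(n-1,r)$. Then $\sum_m|m|^{2r'}|\widehat\tau(m)|^2<\infty$, so the coefficients $\widehat\tau(m)/(2\pi i\,m\cdot\alpha)$, $m\neq0$, define an $L^2$ function. Its derivative in direction $\alpha$ is $\tau-\widehat\tau(0)$. By \S\ref{sec:tc}, the time-change is isomorphic to a linear flow.
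\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Take $\delta=1/2$. Under (d), Lemma \ref{lem:choice} shows that $w_j^{1/2}|m_j|^r$ is bounded for every $r$, so $\xi$ is smooth. Under (d$'$), it shows that $w_j^{1/2}e^{c|m_j|/8}$ is bounded, so $\xi$ is real-analytic. In both cases, \eqref{eq:dense} gives (a) together with the density statement. The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are immediate.

To conclude, assume that $\tau$ is smooth and (d) fails, or that $\tau$ is real-analytic and (d$'$) fails. We show that the time-change is rigid. Let $\kappa_0$ be the average of $\tau$, let $\tau_K$ be the sum of its Fourier modes with $|m|\leq K$, and set $Q_K=\lceil K/\psi_\alpha(K)\rceil$. In the smooth case, there is $r$ such that $\psi_\alpha(K)\geq K^{-r}$ for infinitely many $K$. In the analytic case, for every $c>0$ we have $\psi_\alpha(K)\geq e^{-cK}$ for infinitely many $K$. In either case, along a sequence of $K$ tending to infinity,
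\begin{equation}\label{eq:trunc}
Q_K^n\,\|\tau-\tau_K\|_\infty\to0 .
\end{equation}

The function $\tau_K-\kappa_0$ is the derivative in direction $\alpha$ of a trigonometric polynomial $u_K$. Since $\sum_m|m||\widehat\tau(m)|<\infty$, we have $\|\nabla u_K\|_\infty=O(1/\psi_\alpha(K))$. By Dirichlet's Theorem, there is an integer $1\leq s_K\leq Q_K^n$ such that $\dist(s_K\alpha,\Z^n)\leq1/Q_K$. No non-zero multiple of $\alpha$ belongs to $\Z^n$, hence $s_K\to\infty$. For every $x$,
$$
|I_{s_K}\tau(x)-\kappa_0s_K|\leq|u_K(x+s_K\alpha)-u_K(x)|+s_K\|\tau-\tau_K\|_\infty\leq O(1/K)+Q_K^n\|\tau-\tau_K\|_\infty .
$$
The right-hand side tends to zero along the sequence in \eqref{eq:trunc}. Since $\min\tau>0$, it follows that $\phi^\tau_{\kappa_0s_K}(x)=x+(s_K+o(1))\alpha$, uniformly in $x$. These maps converge uniformly to the identity of $\T^n$, so (c) fails.
\end{proof}

\begin{thebibliography}{99}

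\bibitem{AFK} F.~Abdedou, B.~Fayad, A.~Kessi, \emph{Analytic reparametrizations of translation toral flows with countable Lebesgue spectrum}, arXiv:2208.10571.

\bibitem{AFT} F.~Abdedou, B.~Fayad, J.-P.~Thouvenot, \emph{Inducing countable Lebesgue spectrum}, arXiv:2409.00396.

\bibitem{AH} S.~Agmon, L.~H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. \textbf{30} (1976).

\bibitem{Fay02} B.~Fayad, \emph{Analytic mixing reparametrizations of irrational flows}, Ergodic Theory Dynam. Systems \textbf{22} (2002).

\bibitem{Fay06} B.~Fayad, \emph{Smooth mixing flows with purely singular spectra}, Duke Math. J. \textbf{132} (2006).

\bibitem{FFK} B.~Fayad, G.~Forni, A.~Kanigowski, \emph{Lebesgue spectrum of countable multiplicity for conservative flows on the torus}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem{FKW} B.~Fayad, A.~Katok, A.~Windsor, \emph{Mixed spectrum reparameterizations of linear flows on $\T^2$}, Mosc. Math. J. \textbf{1} (2001).

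\bibitem{FU} G.~Forni, C.~Ulcigrai, \emph{Time-changes of horocycle flows}, J. Mod. Dyn. \textbf{6} (2012).

\bibitem{Hel} H.~Helson, \emph{Cocycles on the circle}, J. Operator Theory \textbf{16} (1986).

\bibitem{Kah} J.-P.~Kahane, \emph{Some random series of functions}, 2nd ed., Cambridge University Press, 1985.

\bibitem{Kat67} A.~Katok, \emph{Spectral properties of dynamical systems with an integral invariant on the torus}, Funct. Anal. Appl. \textbf{1} (1967).

\bibitem{Kat03} A.~Katok, \emph{Combinatorial constructions in ergodic theory and dynamics}, University Lecture Series 30, Amer. Math. Soc., 2003.

\bibitem{Khi} A.~Khintchine, \emph{\"Uber eine Klasse linearer diophantischer Approximationen}, Rend. Circ. Mat. Palermo \textbf{50} (1926).

\bibitem{Koc72} A.~V.~Kochergin, \emph{On the absence of mixing in special flows over the rotation of a circle and in flows on a two-dimensional torus}, Dokl. Akad. Nauk SSSR \textbf{205} (1972).

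\bibitem{Koc02} A.~V.~Kochergin, \emph{A mixing special flow over a circle rotation with almost Lipschitz function}, Sb. Math. \textbf{193} (2002).

\bibitem{Kol53} A.~N.~Kolmogorov, \emph{On dynamical systems with an integral invariant on the torus}, Dokl. Akad. Nauk SSSR \textbf{93} (1953).

\bibitem{Kol54} A.~N.~Kolmogorov, \emph{Th\'eorie g\'en\'erale des syst\`emes dynamiques et m\'ecanique classique}, Proceedings of the International Congress of Mathematicians, Amsterdam, 1954.

\bibitem{Mos} N.~G.~Moshchevitin, \emph{Khintchine's singular Diophantine systems and their applications}, Russian Math. Surveys \textbf{65} (2010).

\bibitem{Rav} D.~Ravotti, \emph{Polynomial mixing for time-changes of unipotent flows}, arXiv preprint, November 2020.

\bibitem{Shk} M.~D.~\v{S}klover, \emph{Classical dynamical systems on the torus with continuous spectrum}, Izv. Vyssh. Uchebn. Zaved. Mat. (1967), no.~10.

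\bibitem{Yoc} J.-C.~Yoccoz, \emph{Petits diviseurs en dimension 1}, Ast\'erisque \textbf{231} (1995).

\end{thebibliography}

\end{document}
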